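\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\def\fa{{\mathcal F}}
\def\OO{{\mathcal O}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\sing{\operatorname{sing}}
\def\dv{\operatorname{div}}

\title[Integrable one-forms on projective manifolds]{Integrable one-forms on projective manifolds:\\ the Cerveau--Lins Neto alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study codimension one holomorphic foliations, with arbitrary singularities, on complex projective manifolds of dimension $n\geq 3$. We prove that {\em such a foliation is transversely projective or is the pull-back of a foliation on a surface by a rational map}. This is the conjecture of Cerveau and Lins Neto. Brunella's conjecture follows: a foliation on $\PP^n$ without invariant hypersurface comes from $\PP^2$. The central point concerns a foliation on a threefold which is not a pull-back. After reduction of singularities all its separatrices converge, and the singular curves on a transcendental separatrix are negative definite. Together with some relative cohomology, this allows us to run the Godbillon--Vey algorithm across the singular set.
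\end{abstract}

\maketitle

\section{Introduction and main results}

From dimension three on, the condition $\omega\wedge d\omega=0$ is a severe constraint. One expects an integrable one-form either to have a first integral or to come from two variables. Malgrange's theorem \cite{Mal} is the local model: a singular set of codimension at least three forces a holomorphic first integral. Cerveau and Sc\'ardua \cite{CS} reach the same conclusion for integrable deformations of $df$, when $(f=0)$ is reduced, irreducible and has normal crossings in codimension two. Their example showing that the last hypothesis is needed is a cylinder over a plane foliation. We prove here that, for rational forms, pull-backs from surfaces are the only exceptions, once first integrals may have monodromy in $\mathrm{PSL}_2(\C)$. Nothing is assumed on the singular set, and the form need not be close to an exact one.

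\subsection{Main results}

Let $X$ be a complex projective manifold and $\fa$ the codimension one foliation defined by an integrable rational one-form $\omega_0$. Its singular set is $\sing(\fa)$ and its normal bundle is $N_\fa$.

\begin{Definition}
A {\it Godbillon--Vey sequence} for $\fa$ is an integrable formal one-form
\[
dz+\omega_0+z\omega_1+z^2\omega_2+\cdots
\]
where the $\omega_j$ are meromorphic one-forms and $\omega_0$ defines $\fa$. The foliation is {\it transversely projective} if it has such a sequence on $X$ with $\omega_j=0$ for $j\geq3$.
\end{Definition}

We prove in \S~\ref{section:GV}:

\begin{Theorem}\label{Theorem:1}
Let $\fa$ be a codimension one singular holomorphic foliation on a complex projective manifold $X$. Then $\fa$ is transversely projective, or it is the pull-back of a foliation on a projective surface $Y$ by a dominant rational map $X\dashrightarrow Y$.
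\end{Theorem}

\begin{Remark}
This statement is usually called the Cerveau--Lins Neto conjecture. It appeared in \cite{CLLPT}; see \cite{Bar} for a recent discussion. It was known for foliations with a finite Godbillon--Vey sequence \cite{CaS,CLLPT}, for members of a pencil \cite{Ce,BP}, and for foliations with pseudo-effective conormal bundle \cite{To}. Further results concern low degree on $\PP^n$ \cite{CLN}, trivial canonical class \cite{LPT} and compact leaves \cite{CLPT}.
\end{Remark}

Brunella's conjecture (see \cite{Ce}) is a consequence (\S~\ref{section:example}):

\begin{Theorem}\label{Theorem:2}
A codimension one foliation on $\PP^n$, $n\geq3$, has an invariant algebraic hypersurface or is the pull-back of a foliation on $\PP^2$ by a rational map.
\end{Theorem}

Both rest on the following result (\S~\ref{section:transcendental}).

\begin{Theorem}\label{Theorem:3}
Let $\fa$ be a foliation on a smooth projective threefold, with singularities reduced as in \S~\ref{section:crossings}. Assume that $\fa$ is not a pull-back from a surface. Then every separatrix $S$ converges. If $S$ is not contained in a projective surface, the curve $S\cap\sing(\fa)$ has negative definite intersection form in $S$.
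\end{Theorem}

The general scheme is that of \cite{Mal,CS}: a statement on fundamental groups and a lemma of relative cohomology feed an inductive construction. Several other ideas are borrowed. The summation over separatrices in \S~\ref{section:crossings} is in the spirit of Garland \cite{Ga}. The rank two bundles of \S~\ref{section:GV} are used as by Bogomolov and Reider \cite{Re}. In \S~\ref{section:transcendental} we use the $L^2$ method of Gromov and Napier--Ramachandran \cite{Gr,NR}, auxiliary polynomials as in the arithmetic algebraicity criteria for leaves \cite{Bo}, a $p$-adic version of Ueda's concavity near a nodal curve \cite{Ue}, and the effect of a lifting modulo $p^2$ on the Cartier operator, exploited by Mendson and Pereira \cite{MP}.

\section{Separatrices with normal crossings}\label{section:crossings}

Unless otherwise stated, $X$ is from now on a smooth projective threefold, $H$ is an ample divisor, and
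\begin{equation}\tag{$*$}
\text{no algebraic family of curves tangent to $\fa$ covers $X$.}
\end{equation}
This means that $\fa$ is not a pull-back from a surface \cite[Lemma 2.4]{LPT}. Condition $(*)$ is preserved by generically finite maps and by field automorphisms of $\C$.

\begin{Theorem}[Cano \cite{Ca}]
After finitely many blow-ups with smooth centers, $\fa$ is given at each point, in formal coordinates, by one of the forms
\[
\sum_{i\leq\tau}a_i\frac{dx_i}{x_i},\qquad
\sum_{i\leq k}a_i\frac{dx_i}{x_i}+\psi(x_1^{a_1}\cdots x_k^{a_k})\sum_{2\leq i\leq\tau}\lambda_i\frac{dx_i}{x_i}\qquad(1\leq k\leq\tau\leq3).
\]
In the first, the $a_i\in\C$ satisfy no non-trivial linear relation with coefficients in $\Z_{\geq0}$. In the second, the same holds for $\lambda_{k+1},\dots,\lambda_\tau$, the $a_i$ are positive integers, $\psi\neq0$ and $\psi(0)=0$.
\end{Theorem}

In the second case we put $a_i=0$ for $i>k$. We call $a_i$ the {\it weight} of the branch $(x_i=0)$. The weights at a point are defined up to a common factor.

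We recall some facts from \cite{CC,Ca}. The singular set is the union of the curves $x_i=x_j=0$, $i<j\leq\tau$. Off the triple points ($\tau=3$), $\fa$ is locally a cylinder over a plane singularity. This is a saddle-node if one weight is zero, and is non-degenerate otherwise. The branches are transversely formal along the singular curves. They glue into finitely many connected formal surfaces, the {\it separatrices}. A separatrix which converges at one point converges everywhere, and this happens if its weight is somewhere non-zero.

We blow up the triple points and then the singular curves, which preserves the normal forms. Each separatrix $V$ is then a smooth embedded formal surface along the simple normal crossings curve $C_V=V\cap\sing(\fa)$. If $V$ lies in an irreducible projective surface, we call it {\it algebraic} and replace it by that surface. Otherwise it is {\it transcendental}, and $C_V$ is connected. The algebraic separatrices form an invariant simple normal crossings divisor $D$.

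Linearizing $\fa$ along $V$ gives a flat connection on the normal bundle of $V$, with poles on $C_V$. The normal forms show the following.
\begin{enumerate}
\item[(a)] If the weight of $V$ is nowhere zero, the connection is logarithmic. The residue formula gives $V|_V\equiv-\sum_\Gamma b_\Gamma\Gamma$ on compact curves. Here $\Gamma$ runs over the components of $C_V$, and $b_\Gamma=a_{V'}/a_V$ where $V'$ is the other branch through $\Gamma$.
\item[(b)] Where $V$ has weight zero, the connection form is $dt$ plus a logarithmic form, and $1/t$ is a unit times a positive power of $x^a=\prod x_i^{a_i}$. The function $t$ is canonical modulo regular functions. Hence its polar divisor $Q_V$ is well defined, and $\OO(Q_V)$ is trivial on the support of $Q_V$.
\end{enumerate}
A component $\Gamma$ of $C_V$ is {\it good for $V$} if $a_V\neq0$ along $\Gamma$ and $b_\Gamma\in\Q$, so that $b_\Gamma\geq0$. We call $V$ {\it good} if all the components of $C_V$ are good for $V$.

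\begin{Lemma}\label{Lemma:bad}
If $V$ is not good, the curves which are not good for $V$ support a non-zero effective divisor of non-negative self-intersection.
\end{Lemma}

\begin{proof}
If $Q_V\neq0$, take $Q_V$. Otherwise choose a $\Q$-linear map $\ell\colon\C\to\Q$ with $\ell(1)=0$ and $\sum\ell(b_\Gamma)\Gamma\neq0$. By (a) this divisor has degree zero on every compact curve. So its positive and negative parts have non-negative self-intersection.
\end{proof}

We admit Theorem~\ref{Theorem:3} until \S~\ref{section:transcendental}. It shows that a transcendental separatrix $S$ is convergent and good. The {\it cluster} of $S$ is the smallest set $\mathcal K$ of separatrices which contains $S$ and every good algebraic separatrix meeting one of its members. Let $Z$ be the union of $C_S$ and of the algebraic members of $\mathcal K$. Let $U_S\subset U$ be regular neighborhoods of $C_S$ and $Z$ in $X$. Removing all separatrices from them gives $U_S^*\subset U^*$. The next statement plays the role of the L\^e--Saito theorem in \cite{CS}.

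\begin{Proposition}\label{Proposition:cluster}
\begin{enumerate}
\item There are $a_V\in\Q_{>0}$, $V\in\mathcal K$, with $a_S=1$, which together with $a_V=0$ for $V\notin\mathcal K$ give the weights at every point of $Z$.
\item The group $\pi_1(U_S^*)$ maps onto every finite quotient of $\pi_1(U^*)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Take a connected finite covering of $U^*$, possibly trivial. Extend it to a normal ramified covering $U'\to U$. It has quotient singularities, so intersection numbers are defined. Along $Z$ the weights are non-negative rationals up to a common factor, so they have monodromy in $\Q_{>0}$. Let $\tilde U\to U'$ be the connected unramified covering defined by this monodromy. It is trivial or infinite.

Pulling back $\sum a_VV$ gives a locally finite divisor $A=\sum a_WW$ on $\tilde U$. We only consider components with $a_W>0$, and we put $\bar W=a_WW$. Each of them maps isomorphically to its image in $U'$. By (a), $A$ has degree zero on all compact curves over $Z$.

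The compact $W$ are those over $\mathcal K\setminus\{S\}$. On a non-compact $W$, the curves over $Z$ are negative semi-definite. If $W$ lies over a transcendental separatrix, they are even negative definite, by Theorem~\ref{Theorem:3}. Otherwise $W$ lies over a piece of an algebraic $V$ which is not good. This piece has positive rational weight along $Z$, so its curves in $Z$ meet only curves which are good for $V$. Lemma~\ref{Lemma:bad} and the Hodge index theorem on $V$ then apply.

Fix a component $S_0$ over $S$. Consider the reversible random walk on the components with conductances $\bar W\cdot\bar W'\cdot H$, stopped when it reaches a non-compact component. Let $c_W$ be the probability that the walk from $W$ stops at $S_0$. Thus $c_{S_0}=1$, and $c_W=0$ for the other non-compact $W$. Put
\[
z_W=\sum_{W'\neq W}(c_{W'}-c_W)\,\bar W'|_W .
\]
This divisor is supported on compact curves over $Z$. If $W$ is compact then $z_W\cdot H=0$, because $c$ is harmonic at $W$. Hence $z_W^2\leq0$ for every $W$.

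We expand the squares and use $2\sum(c'-c)(c''-c)=\sum(c-c')^2$, where both sums are cyclic over three numbers. This gives
\begin{equation}\label{eq:sum}
\sum_Wa_Wz_W^2=\sum_{\{W,W'\}}(c_W-c_{W'})^2\;\bar W\cdot\bar W'\cdot A=0 .
\end{equation}
To justify the rearrangement it is enough to have $\sum a_W^3c_W^2<\infty$, since there are finitely many components up to deck transformations. The total conductance $m_W$ at $W$ is comparable to $a_W^2$. By reversibility, $\sum m_Wc_W/m_{S_0}$ is the expected duration of the walk after it leaves $S_0$. This is finite, because the walk projects to an absorbing chain with finitely many states. So $\sum a_W^2c_W<\infty$, which suffices as $0\leq c_W\leq1$.

By \eqref{eq:sum} we have $z_{S_0}^2=0$, hence $z_{S_0}=0$. So $c=1$ on the neighbors of $S_0$. By the maximum principle and connectedness, $c=1$ everywhere. Thus $S_0$ is the only non-compact component of $A$. In particular $\tilde U=U'$, and (1) follows. Also the preimage of $U_S^*$ in $U'$ is connected, which is (2).
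\end{proof}

A good separatrix never has weight zero, so distinct clusters are disjoint.

At a point of a member of $\mathcal K$, take holomorphic coordinates on a polydisc in which the separatrices are $(x_i=0)$, $i\leq\tau$. Put $y=\prod_{a_i>0}x_i$, and let $\mathcal A$ be the $y$-adic completion of $\OO[\log x_1,\dots,\log x_\tau]$. A {\it Dulac first integral} is a first integral of $\fa$ of the form $x^a\exp f$ with $f\in\OO+y\mathcal A$.

\begin{Lemma}\label{Lemma:Dulac}
Along the cluster of $S$ there is a multivalued Dulac first integral $\Phi$ whose determinations differ by left composition with formal diffeomorphisms of $(\C,0)$. Its local monodromy around $S$ is trivial.
\end{Lemma}

We deduce this from Proposition~\ref{Proposition:cluster} in \S~\ref{section:relative}.

\section{Godbillon--Vey sequences, proof of Theorem~\ref{Theorem:1}}\label{section:GV}

We shall use two known criteria.

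\begin{Theorem}[Cerveau, Lins Neto, Loray, Pereira, Touzet \cite{CLLPT}]\label{Theorem:CLLPT}
The conclusion of Theorem~\ref{Theorem:1} holds if $\fa$ has a Godbillon--Vey sequence on $X$ which is finite, or one with $\omega_0\wedge\omega_1\wedge\omega_2=0$. Moreover, $\fa$ is transversely projective if its pull-back by a dominant rational map is.
\end{Theorem}

\begin{Theorem}[Touzet \cite{To}]\label{Theorem:Touzet}
If $D$ is an invariant normal crossings divisor and $N_\fa^*(D)$ is pseudo-effective, then $\fa$ is transversely projective.
\end{Theorem}

Indeed, if a power of $N_\fa^*(D)$ has a section, then $\fa$ is given on a ramified covering by a logarithmic, hence closed, form. Otherwise \cite[Theorem 2]{To} shows that $\fa$ is induced by a tautological foliation on a quotient of a polydisc.

For a $\Q$-divisor $A$, we write $\OO(-A)$ for the sheaf of meromorphic functions with $\dv f\geq A$. Fix the rational form $\omega_0$. Two Godbillon--Vey sequences starting with $\omega_0$ are related by a unique change of variable $z\mapsto z+\sum_{j\geq1}f_jz^{j+1}$.

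\begin{Definition}
Let $P$ be a $\Q$-divisor. A {\it $P$-atlas} is an open covering of $X$ with a Godbillon--Vey sequence starting with $\omega_0$ on each open set, such that:
\begin{enumerate}
\item the changes of variable on the overlaps satisfy $\dv f_j\geq jP$;
\item $\dv\omega_j\geq jP-E$ for all $j$, for some fixed divisor $E$.
\end{enumerate}
\end{Definition}

We take $E$ larger than the sum of $P$ and its support. Then (2) is preserved by changes of variable satisfying (1). A $P$-atlas is a $P'$-atlas for every $P'\leq P$, and it pulls back under generically finite morphisms. Let $-P_0$ be the divisor of $\omega_0$ as a section of $\Omega^1(\log D)$. Thus $P_0\sim N_\fa-D$.

\begin{Proposition}\label{Proposition:atlas}
Let $P=P_0+\sum a_VV$, summed over the algebraic members of all clusters. Then $\fa$ has a $P$-atlas, and $P^2\equiv0$.
\end{Proposition}

\begin{proof}
At most one transcendental separatrix passes through a point, and its weight is non-zero. So $\fa$ is locally given by a nowhere vanishing section $\omega$ of $\Omega^1(\log D)$. Choose a logarithmic vector field $\xi$ with $\omega(\xi)=1$. The forms $L_\xi^j\omega/j!$ make up a sequence with coefficients in $\Omega^1(\log D)$ and nowhere vanishing first term. We call such sequences {\it logarithmic}. Two of them differ by a change of variable with holomorphic coefficients. Rescaling $z$ so that the first term is $\omega_0$, we get a $P_0$-atlas.

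We improve it along a cluster. In one of the polydiscs above, the monodromies of $\Phi$ around the $(x_i=0)$ commute. After composing $\Phi$ with a formal diffeomorphism, they are $e^{2\pi\sqrt{-1}a_i}\exp(2\pi\sqrt{-1}\,v_i)$. Here the formal vector fields $v_i=v_i(\zeta)\partial_\zeta$ have order at least two, and commute with each other and with the rotations. The one attached to $S$ is zero. Put
\[
w=\exp\Bigl(-\sum\log x_i\cdot v_i\Bigr)(\Phi).
\]
Then $w/x^a$ has no monodromy, so it is a unit free of logarithms. Let $m$ be the monomial $x^a$ without the factor of $S$, and consider
\begin{equation}\label{eq:model}
\frac1m\Bigl(d\zeta+\sum v_i(\zeta)\frac{dx_i}{x_i}\Bigr),\qquad \zeta=w+mz .
\end{equation}
This is a logarithmic sequence for $\fa$, with coefficients in the $y$-adic completion. Its $j$-th term is divisible by $m^{j-1}$. On an overlap we have $\Phi'=h\circ\Phi$, and
\[
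\zeta'=\exp\Bigl(-\sum\log x_i'\cdot v_i'\Bigr)\circ h\circ\exp\Bigl(\sum\log x_i\cdot v_i\Bigr)(\zeta).
\]
For each separatrix through a point of the overlap, $h$ conjugates $v_i$ to $v_i'$. So the singular logarithms cancel. Hence the coefficient of $z^{j+1}$ in $z'$ is divisible by $m^j$.

Finally, \eqref{eq:model} comes from a holomorphic logarithmic sequence by a change of variable $g$ with coefficients in the completion. Fix $N$ large. Choose successively $k_j$ divisible by $y^{N(j+1)}$ so that the composite of $g$ with $z\mapsto z+\sum_{j\geq0}k_jz^{j+1}$ has holomorphic coefficients. The resulting sequences are holomorphic and keep the divisibilities above. We use them near the algebraic members of the clusters, and arbitrary logarithmic sequences away from these. This gives a $P$-atlas.

We compute $P^2$ on a general sufficiently ample surface by the index formulas \cite[Chapter 3]{Br}. Tangency points contribute zero. Consider a singular point on $V\cap V'$, with Camacho--Sad indices $c,c'$. Let $a,a'$ be the numbers of Proposition~\ref{Proposition:cluster}, taken to be zero outside the clusters. Locally $P$ is $N_\fa-(1-a)V-(1-a')V'$.

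At a non-degenerate point, the local contributions to $N_\fa^2$, $N_\fa\cdot V$, $N_\fa\cdot V'$ are $c+c'+2$, $c+1$, $c'+1$. The point therefore contributes $ca^2+c'a'^2+2aa'$ to $P^2$. This is zero, since either $a=a'=0$ or $c=1/c'=-a'/a$. At a saddle-node of Milnor number $\kappa+1$ with weak separatrix $V'$, we have $c=0$ and $a'=0$. The three contributions are now $2\kappa+2+c'$, $1$ and $\kappa+1+c'$. The total is again zero.
\end{proof}

We call a $\Q$-divisor $A\not\equiv0$ {\it spherical} if the following exist: a generically finite morphism $\pi\colon X'\to X$ from a smooth projective threefold, and a multivalued holomorphic map $f\colon X'\to\PP^1$ with monodromy in $\mathrm{PU}(2)$, such that the pull-back $\Theta$ of the Fubini--Study form represents a positive multiple of $\pi^*A$.

\begin{Lemma}\label{Lemma:spherical}
If $P$ is spherical, then $\fa$ is transversely projective.
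\end{Lemma}

\begin{proof}
We replace $X$ by a covering $X'$ as above on which $P$ is integral and the preimage of $D$ has simple normal crossings. The bundle $\OO(P)$ has a metric with curvature proportional to $\Theta$. Let $\nabla$ be its Chern connection. It is holomorphic and flat along the foliation $df=0$, which we define by a rational form $\omega'$.

View $\omega_0$ as a section of $\Omega^1(\log D)\otimes\OO(P)$, and let $r$ be its residue on a component $V$ of $D$. Since $\Theta^2=0$, Stokes' formula gives $\int_V\nabla r\wedge\overline{\nabla r}\wedge\Theta=0$. So $\nabla r\wedge df=0$ on $V$, and $\nabla\omega_0\wedge df$ has no poles. We now apply Stokes' formula to $\omega_0\wedge\overline{\nabla\omega_0}\wedge\Theta$ outside a thin tube around $D$. The boundary term tends to zero, and we get $\nabla\omega_0\wedge df=0$.

If $\omega_0\wedge\omega'=0$, then $f$ gives the projective structure. Otherwise the last identity says that $\nabla$ and the Bott connection of $\fa$ agree on the common kernel of $\omega_0$ and $\omega'$. So there is a rational form $\theta$ with $d\omega_0=\theta\wedge\omega_0$ and $d\theta\wedge\omega'=0$. If $d\theta=0$ we are done. If not, we rescale $\omega'$ so that $d\theta=\omega_0\wedge\omega'$. Differentiating and using the integrability of $\omega'$, we find
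\[
d\omega'=(g\omega_0-\theta)\wedge\omega'
\]
for a rational function $g$. The triple $(\omega_0,-\theta,-\omega'/2)$ begins a Godbillon--Vey sequence. If $g=0$ it is a projective structure. If $g\neq0$, we reduce to $g=1$ by replacing $\omega_0,\theta,\omega'$ with $g\omega_0$, $\theta+dg/g$, $\omega'/g$. One more differentiation gives $\theta\wedge\omega_0\wedge\omega'=0$. Theorem~\ref{Theorem:CLLPT} and $(*)$ conclude.
\end{proof}

\begin{Lemma}\label{Lemma:Reider}
Let $A$ be a $\Q$-divisor with $A\cdot H^2>0$.
\begin{enumerate}
\item If $A^2\cdot H>0$ and $A\cdot V\cdot H\geq0$ for all surfaces $V$, then $H^1(\OO(-A))=0$.
\item Let $A$ be nef and not spherical, with $A^2\equiv0$. Then there is at most one effective $\Q$-divisor $Q\equiv A$. If there is none, $H^1(\OO(-A))=0$. If there is one, the map $H^1(\OO(-A))\to H^1(\OO(-A+Q/2))$ is zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
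Take $\pi\colon X'\to X$ generically finite, with $X'$ smooth and $A'=\pi^*A$ integral. Let $H'=\pi^*H$ in case (1), and let $H'$ be ample in case (2). The form $q(\alpha,\beta)=\alpha\cdot\beta\cdot H'$ has exactly one positive eigenvalue. It is non-degenerate in case (2).

In case (2), suppose that two distinct effective $\Q$-divisors have class $A'$. Remove their common part and clear denominators. We get $B_1\equiv B_2$, orthogonal to $A'$ and without common component. By the index theorem they are disjoint and numerically proportional to $A'$. So the projectively flat unitary bundle $\OO(B_1)\oplus\OO(B_2)$ has a nowhere vanishing section, and $A$ is spherical. This proves uniqueness, on $X'$ as well as on $X$.

A non-zero class in $H^1(\OO(-A))$ stays non-zero on $X'$, thanks to the trace. It defines an extension
\[
0\to\OO\to\mathcal E\to\OO(A')\to0,\qquad c_2(\mathcal E)=0 .
\]
The bundle $\mathcal E$ is not $H'$-stable. In case (1) it would otherwise be stable for nearby ample classes, against Bogomolov's inequality. In case (2) it would be projectively flat and unitary \cite{UY}, and $A$ would be spherical. So $\mathcal E$ has a saturated subsheaf $\OO(A'-B)$, with $B$ effective and $q(A'-2B,H')\geq0$. The class dies in $H^1(\OO(B-A'))$. Comparing second Chern classes gives $q(A'-B,B)\leq0$. Hence
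\[
0\leq q(A',B)\leq q(B,B),\qquad q(A'-2B,A'-2B)\geq q(A',A')\geq0 .
\]
Thus $B$ and $A'-2B$ lie in the closed positive cone, and $q(A',B)\geq2q(B,B)$. It follows that $q(A',B)=q(B,B)=0$.

In case (1) this forces $q(B,H')=0$. So $B$ is $\pi$-exceptional, and the trace shows that the class was zero. In case (2) it forces $B\equiv\beta A'$ with $0<\beta\leq1/2$. Then $Q=\pi_*B/(\beta\deg\pi)$ has class $A$, and $B=\beta\pi^*Q$ by uniqueness. We conclude by the trace again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem:1}]
We first keep $\dim X=3$ and $(*)$, and show that $\fa$ is transversely projective. Suppose $P\not\equiv0$. As $P^2\equiv0$, the index theorem shows that $P\cdot H_1\cdot H_2\neq0$ for all ample classes $H_1,H_2$ on all modifications of $X$. By connectedness of the ample cones, the sign is constant. If it is negative, or if $P\equiv0$, then $-P$ is pseudo-effective \cite{BDPP}. So is $-P_0\geq-P$, and Theorem~\ref{Theorem:Touzet} applies. We may thus assume that the sign is positive.

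We try to glue the atlas order by order. Suppose that $f_1=\dots=f_{j-1}=0$ on all overlaps. Then $f_j$ is a cocycle of $\OO(-jP)$. If its class vanishes, local changes $\exp(hz^{j+1}\partial_z)$ with $h\in\OO(-jP)$ achieve $f_j=0$. We call this step $j$. After it, $\omega_j$ is a global section of $\Omega^1(E)\otimes\OO(-jP)$, and later steps leave it unchanged. Such a section is zero once $jP\cdot H^2$ exceeds a constant depending on $E$. By Theorem~\ref{Theorem:CLLPT}, it is enough to obtain a finite sequence.

\smallskip\noindent{\it First case: $P$ is not nef.} We desingularize and blow up a curve on which $P$ is negative, and choose a new $H$. Put $q(\alpha,\beta)=\alpha\cdot\beta\cdot H$. Then $q(P,V)<0$ for some surface $V$.

We imitate the Zariski decomposition. Take a maximal set of surfaces with negative definite $q$-matrix such that the orthogonal projection $B$ of $P$ to their span is effective. Put $P'=P-B$. Since $q(P',P')=q(P',P)=-q(B,B)$, the class $P'$ is in the closed positive cone. Suppose $q(P',V)<0$ for a surface $V$. Then every non-zero effective combination of $V$ and our surfaces has negative square. Distinct surfaces pair non-negatively, so $V$ could be added to the set. Hence $q(P',V)\geq0$ for all $V$. In particular $B\neq0$ and $q(P',P')>0$. By Lemma~\ref{Lemma:Reider}(1), every step can be performed in the $P'$-atlas. The sequence obtained is finite.

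\smallskip\noindent{\it Second case: $P$ is nef.} By Lemma~\ref{Lemma:spherical} we may assume that $P$ is not spherical. If its class contains no effective $\Q$-divisor, we conclude as before with Lemma~\ref{Lemma:Reider}(2). Otherwise let $Q\equiv P$ be effective, and put $P_s=P-(1-s)Q\equiv sP$. One divisor $E$ serves for all $0<s\leq1$. We construct rationals $1=s_0\geq s_1\geq\dots>0$ such that step $j$ can be performed with $P_{s_j}$.

Write the changes of variable as $\exp(\sum g_lz^{l+1}\partial_z)$, and let $i=\lfloor(j-1)/2\rfloor$. The terms of index $>i$ commute modulo terms of index $>2i+2\geq j$. So steps $i+1,\dots,j-1$ have not modified $g_j$, which is therefore a cocycle of $\OO(-jP_{s_i})$. By Lemma~\ref{Lemma:Reider}(2) its class dies in $H^1(\OO(-jP_{s_i/2}))$. Let $s_j$ be the largest $s\leq s_{j-1}$ such that it dies in $H^1(\OO(-jP_s))$.

Call $j$ a {\it drop} if $s_j<s_{j-1}$. At a drop, $s_j\geq s_i/2$, and $jP_{s_j}$ has an integral coefficient along some component of $Q$. So $js_j\in\frac1M\Z$ for a fixed integer $M$. Suppose that there are infinitely many drops. For a large drop $j$, let $i'$ be the last drop $\leq i$. Then $js_j>i's_{i'}$, hence $js_j\geq i's_{i'}+1/M$. As $i'\to\infty$ with $j$, we get $js_j\to\infty$ along the drops, and so along all integers. With finitely many drops this is obvious. Thus $jP_{s_j}\cdot H^2\to\infty$, and the sequence is finite.

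\smallskip\noindent{\it Higher dimension.} By \cite[Lemma 2.4]{LPT}, $\fa$ is the pull-back of a foliation having no tangent algebraic curve through a very general point. So we may assume that $\fa$ has this property and that $\dim X\geq4$. The restriction of $\fa$ to a very general sufficiently ample complete intersection threefold $X_3$ satisfies $(*)$. It is therefore transversely projective.

Fix a rational Godbillon--Vey sequence on $X$. The structure on $X_3$ can be written $(\omega_0,\omega_1,\omega_2+s\omega_0)$ with $s\in\C(X_3)$. It amounts to a meromorphic projective connection on the local leaf spaces. Hence $s$ extends meromorphically to a neighborhood in $X$ of the set where $\fa$ is regular and transverse to $X_3$. This set contains a general complete intersection curve. A meromorphic function near such a curve is rational \cite{HM}. So $\fa$ is transversely projective.
\end{proof}

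\section{Necessity of both cases, proof of Theorem~\ref{Theorem:2}}\label{section:example}

\begin{Example}
Jouanolou's foliations on $\PP^2$ have no invariant algebraic curve. The cones over them in $\PP^3$ have no invariant surface, so by the argument below they are not transversely projective. In the other direction, \cite{CLLPT} gives a transversely projective foliation on $\PP^3$, built from a Hilbert modular surface, which is not a pull-back from $\PP^2$. Thus both cases are needed in Theorem~\ref{Theorem:1}, and $n\geq3$ is needed for the alternative to say anything.
\end{Example}

\begin{proof}[Proof of Theorem~\ref{Theorem:2}]
A surface dominated by $\PP^n$ is rational. So by Theorem~\ref{Theorem:1} we may assume that $\fa$ is transversely projective. The poles of the projective connection on the local leaf spaces form an invariant algebraic hypersurface, unless there are none. In that case the structure is regular on $\PP^n\setminus\sing(\fa)$, which is simply connected. Its developing map then extends to a rational first integral, whose fibers are invariant.
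\end{proof}

\section{The case of a transcendental separatrix}\label{section:transcendental}

We now prove Theorem~\ref{Theorem:3}. Of \S~\ref{section:crossings} we use only what precedes Lemma~\ref{Lemma:bad}. Algebraic separatrices converge, so let $S$ be transcendental. Write $C=C_S=\bigcup C_i$ and let $I$ be the ideal of $C$ in $S$. Hypothesis $(*)$ enters through the following fact.

\begin{Lemma}\label{Lemma:function}
No formal function on $S$ has as divisor a positive combination of all the $C_i$.
\end{Lemma}

\begin{proof}
By Grothendieck's existence theorem, the graph of such a function $w$ is the completion of a subscheme of $X_{\C[[w]]}$. Its generic fiber is a curve tangent to $\fa$. It lies in no surface defined over $\C$, as $S$ is transcendental. Spreading it out contradicts $(*)$.
\end{proof}

\subsection{Taylor coefficients}

Embed $X$ in a projective space by $H$. Our data are defined over a finitely generated ring $R\subset\C$, with fraction field $K$. We enlarge $R$ when necessary. Along a small affine open subset $C_i^\circ\subset C_i$, choose \'etale coordinates $(x,y,z)$ such that $C_i=(x=y=0)$ and the planes $y=0$, $x=0$ are tangent to $S$ and to the other separatrix. The restriction to $S$ of a regular function $s$ is a series $\sum s_nx^n$ with $s_n\in K[C_i^\circ]$.

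An element of a finitely generated ring has {\it size} $\leq T$ if it is a polynomial of degree $\leq T$ in fixed generators, with integer coefficients bounded by $e^T$. A $p$-adic absolute value on $\bar\Q$ extends to $\bar K$ in such a way that it is the Gauss norm on a transcendence basis. We call this a {\it Gauss extension}.

\begin{Lemma}\label{Lemma:Taylor}
Let $s$ be a monomial of degree $m$ in the affine coordinates.
\begin{enumerate}
\item If $S$ has weight zero along $C_i$, then $s_n\in R[C_i^\circ]$ for all $n$.
\item There are non-zero $\Delta_k\in R$, independent of $s$, such that $\Delta_ks_n$ lies in $R[C_i^\circ]$ and has size $O(k\log^2k)$ for $m,n\leq k$.
\item For a Gauss extension, $\sum s_nx^n$ converges over each compact subset of the Berkovich space of $C_i^\circ$, with a radius independent of $s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On the levels of $z$, the foliation is generated by a vector field with linear part $ax\partial_x+by\partial_y$. We may take $(a,b)=(0,1)$ if $S$ has weight zero, and $(a,b)=(1,\lambda)$ with a constant $\lambda\notin\Q_{>0}$ otherwise. Write $S$ as $y=xu$, $u=\sum_{n\geq1}u_nx^n$. Invariance reads
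\[
a(u+xu')-bu=x\,\Psi(x,u,xu').
\]
By the implicit function theorem, the Taylor coefficients of order $l$ of $\Psi$ and of the coordinates lie in $R[C_i^\circ]$ and have size $O(l+1)$.

Put $d_j=a(j+1)-b$. Then $u_n$ is a sum over $e^{O(n)}$ rooted trees with positive integer labels. The root has label $n$, and each label exceeds the sum of the labels of its children. A tree contributes a product of coefficients of $\Psi$ of total order $O(n)$, times an integer $\leq n^n$, divided by the product of the $d_j$ over its labels. This gives (1). A label $j$ occurs at most $n/j$ times. This gives (2) with $\Delta_k=\prod_{j\leq k}d_j^{\lfloor k/j\rfloor}$.

For (3) we count as in Siegel's linearization theorem. Suppose that the elements of a set $J$ and their mutual differences are all $\geq\ell$. Then at most $2n/\ell$ labels lie in $J$. Indeed, in the induced forest the vertices with at most one child use up $\ell$ units each, and they outnumber the others. Take $J=\{j:|d_j|\leq2^{-e}\}$. If $\lambda$ is algebraic, Liouville's inequality allows $\ell$ to grow exponentially with $e$. If $\lambda$ is transcendental, it is not in the closure of $\Z$ for a Gauss extension, and $J$ is empty for large $e$. Summing over $e$ gives $\prod|d_j|^{-1}\leq e^{O(n)}$.
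\end{proof}

\subsection{The index theorem on a leaf}

\begin{Proposition}\label{Proposition:L2}
Let $S$ be convergent. Then $C$ is negative semi-definite. If $Q\neq0$ is effective and supported on $C$, with $Q^2=0$, then $\OO(Q)|_C$ is unitary flat and of infinite order.
\end{Proposition}

\begin{proof}
Let $L$ be the leaf containing $S\setminus C$, and let $M$ be the complex surface $L\cup C$. Fix a K\"ahler form $\Omega$ on $X$. If $L$ had finite volume, it would be closed in $X\setminus\sing(\fa)$, hence algebraic by Remmert--Stein. So its volume is infinite.

Let $\varphi<-1$ be quasi-plurisubharmonic on $X$ with logarithmic poles exactly on $\sing(\fa)$. Put $\psi=-\delta\log(-\varphi)$ with $\delta>0$ small. Then $\Omega+dd^c\psi\geq\Omega/2$ is complete on $X\setminus\sing(\fa)$, hence on $L$. Near $C$ in $S$, replace $\psi$ by its regularized maximum with a very negative constant. This makes $M$ a complete K\"ahler surface of infinite volume.

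Let $Q$ be any divisor supported on $C$. Write $[Q]=\Theta+dd^cg_0$ with $\Theta$ smooth and compactly supported. Put $\Delta=\Lambda dd^c$ and
\[
f_\epsilon=(\epsilon-\Delta)^{-1}\Lambda\Theta,\qquad\alpha_\epsilon=\Theta+dd^cf_\epsilon .
\]
There are no non-zero $L^2$ harmonic functions on $M$. So $\Lambda\alpha_\epsilon=\epsilon f_\epsilon\to0$ in $L^2$, by the spectral theorem. With suitably normalized norms,
\[
Q^2=\int_M\alpha_\epsilon\wedge\alpha_\epsilon=\|\Lambda\alpha_\epsilon\|^2-\|\alpha_\epsilon\|^2 .
\]
Indeed, this holds with a compactly supported function in place of $f_\epsilon$, and such functions are a core for $\Delta$. Hence $Q^2\leq0$.

If $Q^2=0$, then $\alpha_\epsilon\to0$ in $L^2$. Moreover $\|\Delta f_\epsilon\|_{L^1}\leq2\|\Lambda\Theta\|_{L^1}$. Testing against truncations of $f_\epsilon$, we get $\int_{|f_\epsilon-c|<t}|df_\epsilon|^2=O(t)$, uniformly in $c$ and $\epsilon$. Let $c$ be a median of $f_\epsilon$ on a smoothly bounded connected neighborhood $M_0\Subset M$ of $C$. By the Sobolev--Poincar\'e inequality, $\{|f_\epsilon-c|>t\}\cap M_0$ has measure $O(t^{-2})$. So $f_\epsilon-c$ is bounded in $L^1(M_0)$. A weak limit gives $[Q]=dd^cg$ on $M_0$.

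Thus $Q$ is the divisor of a multivalued function with unitary multipliers, and $\OO(Q)$ is unitary flat near $C$. If $\OO(Q)|_C$ had finite order, the multipliers along $C$ would too, by the maximum principle. A power of the function would be single-valued. Since $C$ is connected and semi-definite, $Q$ has full support. This contradicts Lemma~\ref{Lemma:function}.
\end{proof}

\subsection{Convergence}

\begin{Proposition}\label{Proposition:convergence}
The separatrix $S$ converges.
\end{Proposition}

\begin{proof}
Suppose not. Then $S$ has weight zero everywhere. The other branches through points of $C$ have non-zero weight, since the singularity between two branches of weight zero is non-degenerate. By (b), $Q=Q_S$ has full support and $\OO(Q)|_C$ is trivial. By Proposition~\ref{Proposition:L2}, {\it every conjugate of $S$ by an automorphism of $\C$ diverges as well}.

Choose Zariski local representatives $t_\alpha=1/w_\alpha$ of the function $t$ of (b). Their differences define a class $\upsilon\in H^1(C,\OO_C)$. Let $N$ be the normal bundle of $S$.

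\begin{Claim}\label{Claim:Stokes}
There are $\mu\in\C$ and integers $m_i$ such that the connection on $N$ has a multivalued flat section locally of the form $e^{t_\alpha}w_\alpha^{\mu}\sigma_\alpha$, with the monodromy of $w^\mu$, where $\sigma_\alpha$ generates $N'=N(\sum m_iC_i)$. In particular $N'|_C=\exp(\pm\upsilon)$ in $\operatorname{Pic}(C)$.
\end{Claim}

\begin{proof}
Take local holomorphic coordinates $(x_1,x_2,y)$ in which the other branches are $x_1=0$ and possibly $x_2=0$. Write $S$ as $y=\hat y(x)$. Let $w$ be an equation of $Q$, let $l$ be large, and let $y_l$ be a holomorphic truncation of $\hat y$ modulo $w^{2l}$. After the substitution $y=y_l+w^lu$, the foliation becomes
\[
du=u\Bigl(dt+\sum\mu_i\frac{dx_i}{x_i}\Bigr)+O(w^2).
\]
Here $t=1/w$ for a suitable choice of $w$. The remainder is a logarithmic form in $x$, holomorphic in $u$.

We recall the construction of sectorial solutions \cite{HKM}. For fixed $x_2$ the equation reads $du/dt=(1+\mathrm{const}/t)u+O(t^{-3})$, uniformly in $x_2$. Integrate along rays on which $\operatorname{Re}t\to+\infty$. The contraction principle gives a unique bounded solution on each sector $|\arg t|<3\pi/2-\delta$, $|t|\gg1$. Its graph is invariant by $\fa$: the defect in the direction $x_2$ satisfies a linear equation with solutions growing like $e^t$, but has moderate growth. By uniqueness, the graphs do not depend on the chart.

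Two consecutive solutions overlap around $\arg t=\pi$. Their difference satisfies a linear equation, and equals $(c+o(1))\,e^t\prod x_i^{\mu_i}$ as $w\to0$, with $c$ locally constant. If all the constants $c$ vanished, the solutions would glue and $S$ would converge.

Let $Y$ be the preimage of $C$ in the real oriented blow-up of $S$ along the $C_i$. It is connected and fibers over the circle by $\arg t$. The formal flat sections of $N$ form a local system of rank one on $Y$. The differences above give a non-zero section of it over the fiber $\arg t=\pi$. So it is trivial on one component of this fiber, hence on all of them. Its monodromy therefore factors through $\pi_1(Y)\to\Z$, and is that of some $w^\mu$. The claim follows.
\end{proof}

{\it The class $\upsilon$ is zero.} The bundle $N'$ has degree zero on each $C_i$. This determines $\sum m_iC_i$ up to a rational multiple of $Q$. So for a fixed $M>0$ the point $\nu=N'^{\otimes M}|_C$ is determined algebraically. Over $\operatorname{Spec}R$, regard $\nu$ as a section of the semi-abelian scheme $\operatorname{Pic}^0(C)$, and $\upsilon$ as a section of its Lie algebra. Apply Claim~\ref{Claim:Stokes} to all conjugates of $S$. We get $\nu=\exp(\pm M\upsilon)$ at all complex points given by injective maps $R\to\C$. These are dense, so the identity also holds at the $\bar\Q$-points. By Lang's theorem \cite{La}, on a semi-abelian variety over $\bar\Q$ the exponential of a non-zero algebraic tangent vector is not algebraic. Hence $\upsilon=0$.

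We may thus assume $t_\alpha-t_\beta\in I$. The $\sigma_\alpha$ then trivialize $N'|_C$. In Zariski local frames extending this trivialization, the connection forms are
\[
\theta_\alpha=dt_\alpha+\mu\frac{dw_\alpha}{w_\alpha}+\epsilon_\alpha,\qquad\epsilon_\alpha\in I\,\Omega^1_S(\log C).
\]
They are closed and differ by logarithmic derivatives of units.

{\it Reduction modulo $p$.} Take $R$ smooth over $\Z$. By Lemma~\ref{Lemma:Taylor}(1), and by normality at the remaining points of $C$, the formal surface $S$ and the $\theta_\alpha$ are defined over $R$ to all orders. Reduce them at a closed point of large characteristic $p$, and let $\mathcal C$ be the Cartier operator. It fixes logarithmic derivatives, so the forms $\theta_\alpha-\mathcal C\theta_\alpha$ glue to a global form $\eta$.

This form is closed, because $\theta_\alpha$ lifts to a closed form modulo $p^2$. Indeed, a monomial term $x^{pn}(b_1dx_1/x_1+b_2dx_2/x_2)$ of the lifting has $p(n_1b_2-n_2b_1)\equiv0\bmod p^2$, so its Cartier transform is closed. Also $\mathcal C$ kills exact forms and preserves $I\Omega^1(\log C)$. Therefore, for a constant $\rho$ and for $j=1$,
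\begin{equation}\label{eq:eta}
\eta\equiv dt_\alpha+\rho\frac{dw_\alpha}{w_\alpha}\bmod I^j\Omega^1(\log C),\qquad t_\alpha\equiv t_\beta\bmod I^j .
\end{equation}
For $0<j<p$ the complex $(I^j/I^{j+1})\otimes\Omega^\bullet(\log C)$ is exact, since each of its monomials has an exponent equal to $j$. By exactness in degree one, we can add elements of $I^j$ to the $t_\alpha$ so that the first congruence holds for $j+1$. By exactness in degree zero, so does the second.

Hence, for each $j$ and all large $p$, the trivialization $(w_\alpha)$ of $\OO(-Q)|_C$ extends modulo $I^j$ in characteristic $p$. This is a finite linear problem, so it is also solvable in characteristic zero. By the Mittag-Leffler property there is a formal function with divisor $Q$. This contradicts Lemma~\ref{Lemma:function}.
\end{proof}

\subsection{Auxiliary sections}

In this subsection we suppose that $C$ is not negative definite. By Propositions~\ref{Proposition:L2} and~\ref{Proposition:convergence}, the kernel of its intersection form is spanned by a divisor $Q=\sum q_iC_i$ with all $q_i>0$. Since $Q\cdot C_i=0$, filtering by the ideals $\OO(-jQ)$ gives
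\[
h^0(kQ,\OO(mH))=O(km).
\]
On the other hand $h^0(X,mH)$ grows like $m^3$. So for a small $c>0$ and $k=\lfloor cm^2\rfloor$, there is a non-zero $s\in H^0(X,mH)$ vanishing on $kQ$. It is not zero on $S$, as $S$ is transcendental.

\begin{Lemma}\label{Lemma:height}
Each $\OO(Q)|_{C_i}$ has finite order.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Lemma:Taylor}(2), vanishing on $kQ$ is expressed by linear equations over $R$ of size $O(k\log^2k)$. We keep an independent set of them. For $c$ small, they are fewer than half the unknowns. Siegel's lemma over finitely generated rings \cite{La} then gives a solution $s$ whose coefficients have size $O(k\log^2k)$.

Write $\dv(s|_S)=\sum n_jC_j+B$, where $B$ contains no $C_j$. The numbers $B\cdot C_j$ are non-negative, and $\sum q_jB\cdot C_j=mH\cdot Q$. So they are $O(m)$. Hence $\sum n_jC_j=k'Q+O(m)$ for some $k'\geq k$. Thus $B|_{C_i}$ is an effective divisor of degree $O(m)$. Its class is $-k'Q|_{C_i}$ plus a combination of fixed classes with coefficients $O(m)$.

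We use Moriwaki's heights over $K$ \cite{Mo}. They satisfy the product formula and the usual functorial properties, and the N\'eron--Tate form $\hat h$ vanishes only on torsion points. On $C_i^\circ$, the divisor $B$ is that of $s_{n_i}$. After clearing denominators, the norm of $s_{n_i}$ to $K(z)$ is a polynomial of size $O(k'\log^2k')$, by Lemma~\ref{Lemma:Taylor}(2). The sum of the heights of its roots has the same bound. So does the sum of $\hat h$ over the images of the $O(m)$ points of $B|_{C_i}$ in the Jacobian. By Cauchy--Schwarz,
\[
k'^2\,\hat h\bigl(\OO(Q)|_{C_i}\bigr)=O(m^2+mk'\log^2k').
\]
Since $m=O(\sqrt{k'})$ and $m$ is arbitrarily large, this height is zero.
\end{proof}

After multiplying $Q$ by an integer, $\OO(Q)$ is trivial on each $C_i$. Then $\OO(Q)|_C$ is given by a class $\gamma\in H^1(G,\bar K^*)$, where $G$ is the dual graph of $C$.

\begin{Lemma}\label{Lemma:cycle}
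For every Gauss extension we have $|\gamma|=1$.
\end{Lemma}

\begin{proof}
Suppose not. We build a concave tube around $C$, working with Berkovich curves over the completion of $\bar K$. On such a curve every measure of total mass zero supported on finitely many points is a Laplacian, and subharmonic functions obey the maximum principle \cite{Th}.

At each point of $C_i\setminus C_i^\circ$, take rational functions giving coordinates $(x_1,x_2)$ on $S$ with $C_i=(x_2=0)$. At a node we require the other component to be $(x_1=0)$, and use the same pair for both. By Lemma~\ref{Lemma:Taylor}(3), the coordinates of $X$ converge on $S$ over a small circle $|x_1|=r$. By Cauchy's estimates they converge on a bidisc. After rescaling, this is the closed unit bidisc, and the standard metric of $\OO(H)$ is trivial on it. Let $U_i$ be the complement in $C_i$ of the discs $|x_1|<1$. The curvature of $\OO(H)|_{C_i}$ is $(H\cdot C_i)\mu_i$, for a finitely supported probability measure $\mu_i$ on $U_i$.

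Denote by $e$ a node oriented from $C_i$ to $C_j$, and by $\bar e$ its reverse. Given numbers $\beta_e>0$, put $\delta_i=C_i^2+\sum\beta_e$, summed over the $e$ leaving $C_i$. The normal bundle of $C_i$ in $S$ has a metric with curvature $\delta_i\mu_i$ off the nodes, and with the following unit circles over the punctured discs:
\begin{equation}\label{eq:tube}
\log|x_2|=-\beta_e\log|x_1|-\rho_e .
\end{equation}
At the removed points which are not nodes, $\beta_e$ is replaced by $0$. The metric is unique up to scaling. So $q_i\rho_e=T_i+c_e(\beta)$, where $T_i$ is a free constant and $c_e$ is affine in $\beta$. For $\beta_e^0=q_j/q_i$ we have $\delta_i=0$, and the metric comes from the trivialization of $\OO(Q)|_{C_i}$. Hence $c_e(\beta^0)-c_{\bar e}(\beta^0)$ represents $\pm\log|\gamma|\neq0$.

We claim that one can achieve $\beta_e=\rho_e/\rho_{\bar e}$ for all $e$ and $\delta_i>0$ for all $i$, with $\beta$ near $\beta^0$ and all $T_i$ arbitrarily large. Put $T_i=T+r_i$ with $\sum r_i=0$, and $\beta_e=\beta_e^0\exp(u_e/T)$ with $u_{\bar e}=-u_e$. Given $\kappa_i$ with $\sum\kappa_i=0$, consider the system
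\[
u_e=T\log\frac{T+r_i+c_e(\beta)}{T+r_j+c_{\bar e}(\beta)},\qquad\sum_{e\text{ leaving }C_i}q_iq_ju_e=\frac{\kappa_i}{T}.
\]
At $1/T=0$ it is linear and invertible. It says that $u$ is the harmonic representative $u^0\neq0$ of $\pm\log|\gamma|$. So it is solvable for large $T$, and then
\[
T^2q_i^2\delta_i\longrightarrow\kappa_i+\tfrac12\sum_{e\text{ leaving }C_i}q_iq_j(u_e^0)^2 .
\]
These limits have positive sum, so we can choose the $\kappa_i$ to make each of them positive. This proves the claim.

Fix such data. Write the unit circles over $C_i^\circ$ as $\log|x|=h_i$. Let $U_i^+$ be the union of $U_i$ and of thin open annuli in the removed discs. For the section $s$, put
\[
\phi_i=\max_n\bigl(\log\|s_n\|+nh_i\bigr)\quad\text{on }U_i^+,
\]
with the norm of $\OO(mH)$. This is finite for $T$ large. Only indices $n\geq k$ occur. So $dd^c\phi_i\geq(k\delta_i-mH\cdot C_i)\mu_i$, and for large $m$ the function $\phi_i$ is subharmonic and non-constant.

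On the skeleton of each annulus, $\phi_i$ is the logarithm of the Gauss norm of $s$ as a series in $(x_1,x_2)$, at the radii \eqref{eq:tube}. Indeed, the two charts give the same norm there when $T$ is large, independently of $s$. At a node, the equations \eqref{eq:tube} for $e$ and $\bar e$ describe the same segment, from $(0,-\rho_e)$ to $(-\rho_{\bar e},0)$. The logarithm of the Gauss norm is convex on it, hence bounded by its values at the ends. At the other removed points it decreases with $|x_1|$. Off the skeleton, $\phi_i$ only decreases. So every $\phi_i$ is bounded on $U_i^+$ by $\max_j\max_{U_j}\phi_j$. One of the $\phi_i$ thus has an interior maximum, a contradiction.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem~\ref{Theorem:3}]
Convergence is Proposition~\ref{Proposition:convergence}, and it holds for all conjugates of $S$. Suppose that $C$ is not negative definite, and let $\gamma$ be as above. By Proposition~\ref{Proposition:L2} applied to the conjugates, the values of $\gamma$ have modulus one under every automorphism of $\C$. In particular they are algebraic. By Lemma~\ref{Lemma:cycle} they have modulus one at all finite places too. By Kronecker's theorem they are roots of unity. So $\OO(Q)|_C$ has finite order, which contradicts Proposition~\ref{Proposition:L2}.
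\end{proof}

\section{Some relative cohomology}\label{section:relative}

It remains to prove Lemma~\ref{Lemma:Dulac}, whose notation we keep. Put $\omega_a=\sum a_idx_i/x_i$.

\begin{Lemma}\label{Lemma:relative}
Consider the complex of logarithmic forms modulo $\omega_a$, with coefficients in $y^k\mathcal A/y^{k+1}\mathcal A$. It has $H^1=0$. Its $H^0$ is spanned by the elements $x^{ra}(\log x^a)^j$ that it contains.
\end{Lemma}

\begin{proof}
The complex splits according to the monomials $x^n$ in $x_1,\dots,x_\tau$. Fix an integral basis of the vector fields $\sum b_ix_i\partial_i$ with $b\cdot a=0$. If $n$ is not proportional to $a$, one of them acts as a non-zero integer plus a nilpotent operator. Cartan's formula then gives a contracting homotopy. It is bounded uniformly in $n$ when the degree in the logarithms is bounded, so it preserves convergence. If $n$ is proportional to $a$, we have the de Rham complex in the variables $\log x_i$ ($i\leq\tau$) and $x_i$ ($i>\tau$), relative to $\log x^a$. The Poincar\'e lemma applies to it.
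\end{proof}

\begin{Proposition}\label{Proposition:local}
Dulac first integrals exist at every point of the cluster. Any two are related by
\begin{equation}\label{eq:Dulac}
\log\Phi'=\log\Phi+c+\sum_{r>0,\ ra\in\Z^\tau}\Phi^r\,p_r(\log\Phi),
\end{equation}
with $c\in\C$ and polynomials $p_r$.
\end{Proposition}

\begin{proof}
Let $\omega$ be a nowhere vanishing logarithmic form defining $\fa$. Its residues along the branches of positive weight have the constant ratios $a_i/a_j$ on the intersections. After multiplying $\omega$ by a unit, these residues are the constants $a_i$. Taking residues in $\omega\wedge d\omega=0$ shows that $\omega-\omega_a$ is closed modulo $y$. Its residues vanish at the origin, so it equals $df$ modulo $y$, with $f$ holomorphic. After multiplying one coordinate by a unit, we have $\omega\equiv\omega_a\bmod y$.

The complex of logarithmic forms modulo $\omega$, with coefficients in $\mathcal A$, now has the complexes of Lemma~\ref{Lemma:relative} as graded pieces. In it, $d\log x^a$ is closed and divisible by $y$. Solving order by order, we write it as $-df$ with $f\in y\mathcal A$. Then $x^a\exp f$ is a first integral. Finally, $\log(\Phi'/\Phi)$ is a first integral in $\OO+y\mathcal A$. The description of $H^0$ gives \eqref{eq:Dulac}, order by order.
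\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:Dulac}]
At a general point of $S$, let $\Phi$ be a holomorphic first integral which is a reduced equation of $S$. Consider the preimage of $S\cup Z$ in the real oriented blow-up of the separatrices. It has the homotopy type of $U^*$. By Proposition~\ref{Proposition:local}, $\Phi$ can be continued along all paths in it. We obtain an action of the finitely generated group $\pi_1(U^*)$ by substitutions \eqref{eq:Dulac}, with $r\in\frac1M\Z$ for a fixed $M$.

Fix $N$. Choose $d$ such that the generators have $\deg p_r\leq dr$ for $r<N$. The group then acts linearly on the finite-dimensional space spanned by
\[
\Phi^r(\log\Phi)^j,\qquad1\leq r<N,\quad j\leq d(r-1),
\]
modulo terms with $r\geq N$. Let $F$ be the subspace spanned by the integral powers of $\Phi$. The group $\pi_1(U_S^*)$ acts through the holonomy of $S\setminus C_S$, so it preserves $F$.

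Suppose that some element of $\pi_1(U^*)$ does not preserve $F$. We use the usual separability argument for algebraic subgroups (cf.\ \cite{Be}). The matrices have entries in a finitely generated ring. Modulo a suitable maximal ideal, this element still does not preserve $F$. We get a finite quotient of $\pi_1(U^*)$ onto which $\pi_1(U_S^*)$ does not map. This contradicts Proposition~\ref{Proposition:cluster}(2).

So $F$ is preserved for every $N$, and all determinations of $\Phi$ are formal power series in $\Phi$. The monodromy around $S$ is trivial by the choice of $\Phi$.
\end{proof}

\end{document}
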